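\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\fU}{\mathfrak{U}}
\newcommand{\fV}{\mathfrak{V}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Exp}{\operatorname{Exp}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\ve}{\varepsilon}

\begin{document}
\begin{center}
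Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\LARGE\bf The finite basis problem for\\[4pt] abelian-by-nilpotent groups}\\

{\small
\begin{quote}
\noindent {\em Abstract.}
We answer the finite basis problem for abelian-by-nilpotent groups in the negative. For every prime $p$, we construct continuum many varieties of $p$-groups that are abelian-by-(nilpotent of class three). We also prove that an abelian-by-nilpotent variety is finitely based whenever its nilpotent members have bounded class. This second result rests on a well-quasi-ordering theorem for the irreducible characters of finite nilpotent groups of bounded class and exponent.
\end{quote}}

\section{Introduction}\label{sec:intro}

We study the laws of groups that have an abelian normal subgroup with nilpotent quotient. We show that these laws need not follow from finitely many of them, and we give a general condition under which they do. The first result comes from an infinite antichain of cycles. The second comes from a well-quasi-order on characters.

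A \textbf{variety} is the class of all groups satisfying a given set of laws, and it is \textbf{finitely based} if this set can be chosen finite. We use the notation of \cite{Neu}. Thus $\fA$, $\fN_c$ and $\fB_n$ consist of the abelian groups, the nilpotent groups of class at most $c$, and the groups of exponent dividing $n$, and $\fA_m=\fA\cap\fB_m$. The product $\fU\fV$ consists of the groups with a normal subgroup in $\fU$ and quotient in $\fV$. A variety is \textbf{abelian-by-nilpotent} if it lies in $\fA\fN_c$ for some $c$.

Nilpotent varieties are finitely based by a theorem of Lyndon \cite{Lyn}. Cohen \cite{Coh} used well-quasi-orders to prove the same for metabelian varieties, that is, for subvarieties of $\fA\fA$. Varieties with no finite basis were found in 1970 by Ol'shanskii \cite{Ols}, Adian \cite{Adi} and Vaughan-Lee \cite{VL2}, whose examples lie in $\fN_2\fN_2$. This leaves two natural ways to extend Cohen's theorem, by replacing one or the other factor of $\fA\fA$ with $\fN_c$. Following work of Vaughan-Lee \cite{VL1} and of Bryant and Newman \cite{BN}, Krasil'nikov \cite{Kra} proved that all subvarieties of $\fN_c\fA$ are finitely based. To our knowledge, the corresponding question for $\fA\fN_c$ has remained open; see \cite{GK2} for a survey of the area. Our first result settles it.

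\begin{theorem}\label{thm:negative}
Let $p$ be a prime. Put $n=p^2$ if $p$ is odd and $n=8$ if $p=2$. There are words $w_2,w_3,\dots$ and finite groups $H_2,H_3,\dots$ in $\fA_p(\fN_3\cap\fB_n)$ such that
\[
w_r \text{ is a law of } H_s \quad\Longleftrightarrow\quad r\neq s.
\]
In particular, $\fA_p(\fN_3\cap\fB_n)$ has continuum many subvarieties, and the subvariety defined by all the $w_r$ is not finitely based.
\end{theorem}

The words are written out in \eqref{eq:word}. The remaining results locate the source of this behavior: it can occur only in the presence of nilpotent groups of unbounded class.

\subsection{A well-quasi-order on characters}

Consider pairs $(P,\chi)$, where $P$ is a finite group and $\chi$ is an irreducible complex character of $P$. We call $(P,\chi)$ a \textbf{minor} of $(P',\chi')$ if there are a subgroup $K\leq P'$ and a surjective homomorphism $\pi:K\to P/\ker\chi$ such that $\chi\circ\pi$ is a constituent of $\chi'|_K$. This relation is a quasi-order.

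\begin{theorem}\label{thm:wqo}
Fix $c,n\geq 1$. The pairs $(P,\chi)$ with $P\in\fN_c\cap\fB_n$ are well-quasi-ordered by the minor relation. That is, in every infinite sequence of such pairs, some term is a minor of a later term.
\end{theorem}

The combinatorial input is the restriction theorem of Blatter, Draisma and Rupniewski \cite{BDR} for tensors over a finite field. Our task is to encode a character by boundedly many tensors of bounded order. We do this without the orbit method, so there is no restriction on the primes dividing $n$.

\subsection{Finitely based varieties}

Brady, Bryce and Cossey \cite{BBC} proved that the subvarieties of $\fA_m(\fN_2\cap\fB_n)$ are finitely based when $m$ and $n$ are coprime. As in their work, we reduce the problem to a comparison of irreducible linear groups. Theorem \ref{thm:wqo} makes this comparison possible in every class, and it yields the following more general statement.

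\begin{theorem}\label{thm:positive}
Let $\fV$ be an abelian-by-nilpotent variety. If the nilpotent groups in $\fV$ have bounded class, then $\fV$ is finitely based.
\end{theorem}

Combining this with a variant of Theorem \ref{thm:negative} gives an exact criterion for a large family of product varieties.

\begin{theorem}\label{thm:iff}
Let $m,n,c\geq 1$. If $\gcd(m,n)=1$, then every subvariety of $\fA_m(\fN_c\cap\fB_n)$ is finitely based. The converse holds when $c\geq 5$ and $\gcd(n,30)=1$.
\end{theorem}

We prove Theorem \ref{thm:wqo} in Section \ref{sec:wqo} and deduce Theorem \ref{thm:positive} from it in Section \ref{sec:positive}. Section \ref{sec:negative} contains the constructions behind Theorems \ref{thm:negative} and \ref{thm:iff}. The proof of Theorem \ref{thm:negative} is independent of the two earlier sections.

\begin{remark}
By Cohen's theorem, the class three in Theorem \ref{thm:negative} cannot be lowered to one. We do not determine whether it can be lowered to two.
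\end{remark}

Throughout, $[x,y]=x^{-1}y^{-1}xy$, longer commutators are left-normed, and $\gamma_i$ denotes the $i$th term of the lower central series. Modules are right modules. We write $\Delta$ for the augmentation ideal of a group ring.

\section{Characters of nilpotent groups}\label{sec:wqo}

In this section $p$ is a prime and $k=\F_p$.

\subsection{The restriction theorem}

The following is a special case of the restriction theorem for polynomial generic representations.

\begin{theorem}[\cite{BDR}]\label{thm:BDR}
Fix $d_1,\dots,d_l\geq 1$, and let $\cT$ be the functor $V\mapsto V^{\otimes d_1}\oplus\dots\oplus V^{\otimes d_l}$ on finite-dimensional $k$-vector spaces. Given $T_i\in\cT(V_i)$ for $i=1,2,\dots$, there are $i<j$ and a linear map $\psi:V_j\to V_i$ with $\cT(\psi)(T_j)=T_i$.
\end{theorem}

\begin{corollary}\label{cor:BDR}
Fix $d,d'\geq 1$ and a finite-dimensional $k$-vector space $R$. For $i=1,2,\dots$, let $V_i$ be finite-dimensional and let $\Psi_i:V_i^d\to R$ be a polynomial map of degree at most $d'$. Then there are $i<j$ and a linear map $\varphi:V_i\to V_j$ such that
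\[
\Psi_i(v_1,\dots,v_d)=\Psi_j(\varphi v_1,\dots,\varphi v_d)\qquad\text{for all } v_1,\dots,v_d\in V_i.
\]
\end{corollary}

\begin{proof}
Since $R$ is finite, we may assume that all the $\Psi_i$ have the same constant term. The remaining part of $\Psi_i$ can be written as
\[
\sum_{t=1}^{d'}\ \sum_{\mathbf a\in\{1,\dots,d\}^t}T_{i,\mathbf a}(v_{a_1},\dots,v_{a_t})
\]
with $T_{i,\mathbf a}\in (V_i^*)^{\otimes t}\otimes R$. The tuple $(T_{i,\mathbf a})_{\mathbf a}$ lies in $\cT(V_i^*)$ for a functor $\cT$ independent of $i$. Apply Theorem \ref{thm:BDR} and let $\varphi$ be the transpose of $\psi$.
\end{proof}

\subsection{Extending linear characters}

We recall Jennings' description of the group algebra of a finite $p$-group $P$; see \cite{Jen} and \cite[Chapter 11]{Pas}. The \textbf{dimension subgroups} $D_i=\{g\in P\mid g-1\in\Delta^i\subset kP\}$ satisfy
\begin{equation}\label{eq:dim}
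D_i=\prod_{jp^a\geq i}\gamma_j(P)^{p^a},
\end{equation}
and each $D_i/D_{i+1}$ is elementary abelian. For each $i$, choose elements of $D_i$ representing a basis of $D_i/D_{i+1}$, and give them weight $i$. List all of these as $g_1,\dots,g_N$ in order of nondecreasing weight, and let $\omega_j$ be the weight of $g_j$. Then every element of $P$ is uniquely $g_1^{a_1}\cdots g_N^{a_N}$ with $0\leq a_j<p$. Moreover, for each $i\geq 0$, the products
\begin{equation}\label{eq:jennings}
(g_1-1)^{b_1}\cdots(g_N-1)^{b_N},\qquad 0\leq b_j<p,
\end{equation}
with $\sum_j b_j\omega_j\geq i$ form a basis of $\Delta^i$.

Fix $c\geq 1$ and a power $n$ of $p$, and put
\[
d=cn^2,\qquad R=k[T]/(T^n).
\]
The unit $1+T$ has order $n$ in $R$. We fix an identification of $\langle 1+T\rangle$ with the group of complex $n$th roots of unity.

\begin{lemma}\label{lem:extend}
Let $P\in\fN_c\cap\fB_n$ be finite, let $L\leq P$, and let $\lambda:L\to\langle 1+T\rangle$ be a homomorphism.
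\begin{enumerate}
\item There is a linear map $\Phi:kP\to R$ that vanishes on $\Delta^d$ and agrees with $\lambda$ on $L$.
\item There are a $k$-vector space $V$ and a bijection $\sigma:V\to P$, with $\sigma(0)=1$, such that the induced map $V\to kP/\Delta^d$ is polynomial of degree less than $d$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:dim} we have $D_i=1$ for $i>cn$, so all weights are at most $cn$. Choose the $g_j$ by first choosing elements of $L\cap D_i$ that represent a basis of $(L\cap D_i)/(L\cap D_{i+1})$, and then extending to a basis of $D_i/D_{i+1}$. Let $J$ be the set of indices of the elements chosen in the first step. Every element of $L$ is then an ordered product $\prod_{j\in J}g_j^{a_j}$ with $0\leq a_j<p$.

Put $\mu_j=\lambda(g_j)$ for $j\in J$ and $\mu_j=1$ otherwise. Define $\Phi$ by sending the basis element \eqref{eq:jennings} to $\prod_j(\mu_j-1)^{b_j}$. For $0\leq a_j<p$, the binomial theorem gives
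\begin{equation}\label{eq:binomial}
g_1^{a_1}\cdots g_N^{a_N}=\sum_{b}\ \prod_j\binom{a_j}{b_j}\,(g_1-1)^{b_1}\cdots(g_N-1)^{b_N}.
\end{equation}
It follows that $\Phi(g_1^{a_1}\cdots g_N^{a_N})=\prod_j\mu_j^{a_j}$, so $\Phi$ extends $\lambda$. If $\sum b_j\omega_j\geq d$, then $\sum b_j\geq n$. Each $\mu_j-1$ is divisible by $T$, so $\Phi$ vanishes on $\Delta^d$.

For the second part, let $V=k^N$ and $\sigma(a)=g_1^{a_1}\cdots g_N^{a_N}$. For $b<p$, the function $a\mapsto\binom ab$ on $k$ is a polynomial of degree $b$. Only the terms of \eqref{eq:binomial} with $\sum b_j<d$ survive modulo $\Delta^d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:wqo}]
Let $(P_i,\chi_i)$, $i\geq 1$, be a sequence of pairs. A finite nilpotent group is the product of its Sylow subgroups, and its irreducible characters and their kernels factor accordingly. A finite product of well-quasi-orders is a well-quasi-order, so we may assume that $n$ is a power of $p$.

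Finite $p$-groups are monomial, so $\chi_i=\Ind_{L_i}^{P_i}\lambda_i$ for a linear character $\lambda_i$ of some $L_i\leq P_i$. Take $\Phi_i$, $V_i$ and $\sigma_i$ from Lemma \ref{lem:extend}, and define
\[
\Psi_i(v_1,\dots,v_d)=\Phi_i\big(\sigma_i(v_1)\cdots\sigma_i(v_d)\big).
\]
This is a polynomial map of degree at most $d^2$. Choose $i<j$ and $\varphi:V_i\to V_j$ as in Corollary \ref{cor:BDR}. Let $\Gamma\leq P_i\times P_j$ be generated by the elements
\[
h_v=\big(\sigma_i(v),\sigma_j(\varphi v)\big),\qquad v\in V_i,
\]
and let $\pr_1,\pr_2$ be the two projections of $\Gamma$. Note that $\pr_1$ is surjective.

We claim that the linear map $\Phi_i\circ\pr_1-\Phi_j\circ\pr_2:k\Gamma\to R$ is zero. It vanishes on $\Delta^d$. Since $h_0=1$, the choice of $\varphi$ shows that it also vanishes on every product of at most $d$ generators $h_v$. These products span $k\Gamma$ modulo $\Delta^d$. Indeed, every element of the finite group $\Gamma$ is a product of generators, and we may write each factor as $1+(h_v-1)$, expand, and discard the terms with at least $d$ factors $h_v-1$. This proves the claim.

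Put $A=\pr_1^{-1}(L_i)$ and $A'=\pr_2^{-1}(L_j)$. By the claim, the linear characters $\lambda_i\circ\pr_1$ of $A$ and $\lambda_j\circ\pr_2$ of $A'$ agree on $A\cap A'$. The identity double coset in Mackey's formula therefore gives
\[
\big\langle \Ind_A^\Gamma(\lambda_i\circ\pr_1),\ \Ind_{A'}^\Gamma(\lambda_j\circ\pr_2)\big\rangle\geq 1.
\]
The first of these characters is the irreducible character $\chi_i\circ\pr_1$, because $\pr_1$ is surjective. The second is contained in $\chi_j\circ\pr_2$, again by Mackey's formula. Hence $\chi_i\circ\pr_1$ is a constituent of $\chi_j\circ\pr_2$.

In particular, $\pr_1(\ker\pr_2)\leq\ker\chi_i$. Thus $\pr_1$ induces a surjection $\pi$ from $K=\pr_2(\Gamma)$ to $P_i/\ker\chi_i$, and $\chi_i\circ\pi$ is a constituent of $\chi_j|_K$.
\end{proof}

\section{Finite bases}\label{sec:positive}

Let $\fV$ be as in Theorem \ref{thm:positive}. Choose $c\geq 1$ such that $\fV\subseteq\fA\fN_c$ and all nilpotent groups in $\fV$ have class at most $c$. Let $F$ be the free group on $x_1,x_2,\dots$, and let $F_r=\langle x_1,\dots,x_r\rangle$.

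The largest quotient of $F/\gamma_{c+2}(F)$ that lies in $\fV$ has class at most $c$. Hence $\fV$ has a law
\begin{equation}\label{eq:law}
[x_1,\dots,x_{c+1}]\,y,\qquad\text{for some } y\in\gamma_{c+2}(F).
\end{equation}
Let $\fU$ be the subvariety of $\fA\fN_c$ defined by \eqref{eq:law}. Then $\fU$ is defined by two laws and contains $\fV$, and its nilpotent members have class at most $c$. We will show that the subvarieties of $\fU$ satisfy the descending chain condition.

\subsection{Monolithic groups}

A finite group is \textbf{monolithic} if it has exactly one minimal normal subgroup. The first lemma is standard.

\begin{lemma}\label{lem:structure}
Let $H$ be a finite monolithic abelian-by-nilpotent group that is not nilpotent. Then there is a prime $q$ such that $H=(Q\times P)\ltimes W$, where $W$ is an abelian $q$-group, $Q$ is a $q$-group, $P$ is a nontrivial nilpotent $q'$-group, and $Q\times P$ acts faithfully on $W$.
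\end{lemma}

\begin{proof}
Let $W$ be the last term of the lower central series. It is abelian and nontrivial, and it is a $q$-group for some $q$ because $H$ is monolithic. Since $H/W$ is nilpotent, $H$ has a normal Sylow $q$-subgroup. Let $P$ be a complement to it. Then $P$ is nilpotent and $WP$ is normal in $H$.

Both factors in $W=C_W(P)\times[W,P]$ are normal in $H$. If $[W,P]=1$, then $P$ is normal and $H$ is nilpotent. Hence $[W,P]\neq 1$ and $C_W(P)=1$. By the Frattini argument, $N=N_H(P)$ satisfies $H=NW$, and $N\cap W=C_W(P)=1$. Thus $N$ is nilpotent, so $N=Q\times P$ for a $q$-group $Q$. Finally, $C_N(W)$ is normal in $H$ and meets $W$ trivially, so it is trivial.
\end{proof}

\begin{lemma}\label{lem:exponent}
There is an integer $e\geq 1$ such that, for every $H\in\fU$ as in Lemma \ref{lem:structure}, the exponents of $P$ and $W$ divide $e$.
\end{lemma}

\begin{proof}
In the wreath product $\langle t\rangle\ltimes\Z[t^{\pm1}]$, the subgroup $\gamma_{c+2}$ is the ideal generated by $(t-1)^{c+1}$. Evaluate \eqref{eq:law} with $x_1$ equal to $1\in\Z[t^{\pm1}]$ and all other variables equal to $t$. Up to a power of $t$, the result is $(t-1)^cu(t)$, where $u\in\Z[t]$ and $u(1)=1$. The polynomial $u$ does not depend on $H$, and
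\begin{equation}\label{eq:u}
W\cdot (g-1)^c\,u(g)=0\qquad\text{for all } g\in P.
\end{equation}

The $q'$-group $P$ acts faithfully on $W/qW$, and each $g\in P$ is diagonalizable over $\overline{\F}_q$. Let $\zeta$ be an eigenvalue of $g$. Applying \eqref{eq:u} to the powers of $g$, we see that every power of $\zeta$ other than $1$ is a root of $u$. As $u$ is nonzero modulo $q$, the order of $\zeta$ is at most $1+\deg u$. So the exponent of $P$ divides $(1+\deg u)!$.

Now let $g$ be a central element of $P$ of prime order $\ell$, so that $\ell\leq 1+\deg u$. Both factors in $W=C_W(g)\times[W,g]$ are normal in $H$, and the second is nontrivial. Thus $g-1$ is invertible on $W$. It follows that $W$ is killed by $u(g)$ and by $1+g+\dots+g^{\ell-1}$. The monic irreducible polynomial $1+t+\dots+t^{\ell-1}$ does not divide $u$, since $u(1)=1$. The ideal of $\Z[t]$ generated by the two polynomials therefore contains a positive integer. This integer kills $W$ and depends only on $u$ and $\ell$.
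\end{proof}

\subsection{Identities of modules}

Let $\cO$ be a commutative ring, $N$ a group, and $M$ an $\cO N$-module. For a homomorphism $\alpha$ into $N$, we write $M^\alpha$ for the pullback of $M$ along $\alpha$. The ideal of \textbf{identities} $\Id_\cO(M)\subseteq\cO F$ consists of the elements that annihilate $M^\alpha$ for every $\alpha:F\to N$. It is \textbf{fully invariant}, meaning that it is stable under all endomorphisms of $F$.

\begin{lemma}\label{lem:fox}
Let $W$ and $W'$ be modules on which the groups $N$ and $N'$ act faithfully. If $\Id_\Z(W')\subseteq\Id_\Z(W)$, then every law of $N'\ltimes W'$ is a law of $N\ltimes W$.
\end{lemma}

\begin{proof}
For $v\in F$, the value of $v$ at $x_i=(g_i,w_i)\in N\ltimes W$ is
\[
\Big(v(g),\ \sum_i w_i\cdot(\partial_iv)(g)\Big),
\]
where the Fox derivatives $\partial_iv\in\Z F$ depend only on $v$. By faithfulness, $v$ is a law of $N\ltimes W$ if and only if $v-1$ and all the $\partial_iv$ lie in $\Id_\Z(W)$. The same holds for $W'$.
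\end{proof}

\begin{lemma}\label{lem:finite}
Suppose that $\cO/e\cO$ is finite. Then only finitely many fully invariant ideals of $\cO F$ contain both $e$ and $\Delta^c$.
\end{lemma}

\begin{proof}
Let $\delta_i$ be the endomorphism that sends $x_i$ to $1$ and fixes the other generators. Any $f\in\cO F_r$ is the sum of the elements
\[
f_S=\prod_{i\in S}(1-\delta_i)\prod_{i\notin S}\delta_i\,(f),\qquad S\subseteq\{1,\dots,r\}.
\]
A fully invariant ideal contains $f$ if and only if it contains every $f_S$, and $f_S$ involves only the variables indexed by $S$.

Modulo $\Delta^{|S|}$, the ring $\cO F$ is spanned by products of fewer than $|S|$ elements $x_i-1$. Each such product is killed by $1-\delta_i$ for some $i\in S$, so $f_S\in\Delta^{|S|}$. After renaming variables, we see that an ideal as in the statement is determined by its intersection with $\cO F_c$. This intersection corresponds to an ideal of the finite ring $\cO F_c/(e,\Delta^c)$.
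\end{proof}

\subsection{The descending chain condition}

\begin{proof}[Proof of Theorem \ref{thm:positive}]
Suppose that $\fV$ is not finitely based. Adding its laws to those of $\fU$ one at a time, we obtain a chain $\fU\supseteq\fU_1\supsetneq\fU_2\supsetneq\cdots$. Finitely generated abelian-by-nilpotent groups are residually finite \cite{PHall}, so there is a finite group in $\fU_i$ but not in $\fU_{i+1}$. Let $H_i$ be one of least order. It is monolithic, since otherwise it would embed in a product of two proper quotients.

Nilpotent varieties are finitely based \cite{Lyn}, so the chain $\fU_i\cap\fN_c$ stabilizes. Hence only finitely many $H_i$ are nilpotent. By Lemmas \ref{lem:structure} and \ref{lem:exponent}, we may restrict to an infinite set of indices for which
\[
H_i=(Q_i\times P_i)\ltimes W_i
\]
with one fixed prime $q$. Let $n$ be the $q'$-part of $e$. Then $P_i\in\fN_c\cap\fB_n$.

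Let $\cO=\Z_q[\zeta]$, where $\Z_q$ is the ring of $q$-adic integers and $\zeta$ is a primitive $n$th root of unity, and fix an embedding of $\Q(\zeta)$ in $\mathbb C$. If $K$ is a finite group of exponent dividing $n$, then $\cO K$ is a product of matrix rings over $\cO$, one for each irreducible character $\chi$ of $K$ \cite[Sections 12.3 and 15.5]{Ser}. Write $U_\chi$ for the corresponding $\cO K$-lattice. It is a direct summand of every $\cO K$-lattice whose character contains $\chi$.

Since $Q_i$ commutes with $P_i$, we have a decomposition
\[
\cO\otimes_{\Z_q}W_i=\bigoplus_\chi X_{i,\chi}\otimes_\cO U_\chi,
\]
where $\chi$ runs over the irreducible characters of $P_i$ and the $X_{i,\chi}$ are finite $\cO Q_i$-modules. The kernels of the maps from $W_i$ to these summands are normal in $H_i$ and have trivial intersection, so one of them is trivial. Denote the corresponding character by $\chi_i$ and the corresponding summand by $X_i\otimes U_i$. As a module over $\Z[Q_i\times P_i]$, this summand contains $W_i$ and is contained in a direct sum of copies of $W_i$. Therefore
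\begin{equation}\label{eq:sameid}
\Id_\Z(W_i)=\Id_\Z(X_i\otimes U_i).
\end{equation}

The $q$-group $Q_i\ltimes W_i$ lies in $\fU$, so it has class at most $c$. Thus $\Id_\cO(X_i)$ contains $\Delta^c$, as well as $e$. By Lemma \ref{lem:finite}, we may assume that $\Id_\cO(X_i)$ is an ideal $I$ independent of $i$. By Theorem \ref{thm:wqo}, there are $i<j$ such that $(P_i,\chi_i)$ is a minor of $(P_j,\chi_j)$, say by way of $K\leq P_j$ and $\pi:K\to P_i/\ker\chi_i$.

We claim that $\Id_\Z(X_j\otimes U_j)\subseteq\Id_\Z(X_i\otimes U_i)$. Fix $r$ and homomorphisms $\alpha:F_r\to Q_i$ and $\beta:F_r\to P_i$. Lift the composite $F_r\to P_i/\ker\chi_i$ along $\pi$ to a homomorphism $\beta':F_r\to K$. Then $U_i^\beta$ is a direct summand of $U_j^{\beta'}$.

Next, $X_i^\alpha$ is a quotient of a direct sum of copies of $\cO F_r/(I\cap\cO F_r)$. Because $I=\Id_\cO(X_j)$, this last module embeds in a finite direct sum of modules $X_j^{\alpha'}$ with $\alpha':F_r\to Q_j$. Tensoring with a lattice is exact, so $X_i^\alpha\otimes U_i^\beta$ is a subquotient of a direct sum of modules $X_j^{\alpha'}\otimes U_j^{\beta'}$. It is therefore annihilated by every identity of $X_j\otimes U_j$ in $\Z F_r$, which proves the claim.

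By \eqref{eq:sameid} and Lemma \ref{lem:fox}, every law of $H_j$ holds in $H_i$. Hence $H_i\in\fU_j\subseteq\fU_{i+1}$, a contradiction.
\end{proof}

\section{Independent systems of laws}\label{sec:negative}

In this section $p$ is again a prime and $k=\F_p$. We first construct independent identities for alternating forms. We then exponentiate the forms to obtain modules over nilpotent groups.

\subsection{Cycles in an alternating form}

For $r\geq 1$, let $E_r$ be the following multiset of $pr$ directed edges on the vertex set $\Z/2r$. For each $i=1,\dots,r$, it contains $p-1$ copies of $(2i-1,2i)$ and one copy of $(2i,2i+1)$. We write an edge as $e=(e^-,e^+)$. For an alternating bilinear map $b$ with values in a commutative ring, put
\[
f_r(x_1,\dots,x_{2r})=\prod_{e\in E_r}b(x_{e^-},x_{e^+})=\prod_{i=1}^r b(x_{2i-1},x_{2i})^{p-1}\,b(x_{2i},x_{2i+1}).
\]
When $p=2$ these are products along ordinary cycles. Ganapathy \cite{Gan} used such products to construct non-Noetherian $\mathrm{GL}$-algebras in characteristic two. The argument below works for all $p$.

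\begin{proposition}\label{prop:cycles}
Let $s\geq 2$, and let $\mathbf e_1,\dots,\mathbf e_{2s}$ be the standard basis of $k^{2s}$. There are a finite commutative $k$-algebra $B$ and an alternating bilinear map $b:k^{2s}\times k^{2s}\to B$ such that $f_r$ vanishes identically for all $r\neq s$, while $f_s(\mathbf e_1,\dots,\mathbf e_{2s})\neq 0$. Every $k$-linear combination of values of $b$ has $p$th power zero.
\end{proposition}

\begin{proof}
Let $\Lambda$ be the exterior algebra over $\Z$ on a direct sum of $p$ copies of $\Z^{2s}$, indexed by $a\in\Z/p$. Write $\theta_a(x)$ for the $a$th copy of $x\in\Z^{2s}$. Define
\[
b(x,y)=\sum_a\theta_a(x)\theta_a(y),\qquad D(x_1,\dots,x_{2r})=\prod_a\big(\theta_a(x_1)\cdots\theta_a(x_{2r})\big).
\]
These elements lie in the commutative even part of $\Lambda$, and $b$ is alternating. We claim that
\begin{equation}\label{eq:cycle}
f_r(x_1,\dots,x_{2r})=-p\,\big((p-1)!\big)^r\,D(x_1,\dots,x_{2r}).
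\end{equation}
To see this, note that
\[
b(x,y)^{p-1}=(p-1)!\sum_a\ \prod_{a'\neq a}\theta_{a'}(x)\theta_{a'}(y).
\]
A term in the expansion of $f_r$ is thus given by an omitted index for each factor $b(x_{2i-1},x_{2i})^{p-1}$ and a selected index for each factor $b(x_{2i},x_{2i+1})$. Since $\theta_a(x)^2=0$, the term vanishes unless the omitted and selected indices agree at every vertex. In that case they all equal a single $a$, and the term is $((p-1)!)^r$ times
\[
\theta_a(x_2)\cdots\theta_a(x_{2r})\theta_a(x_1)\prod_{a'\neq a}\big(\theta_{a'}(x_1)\cdots\theta_{a'}(x_{2r})\big)=-D(x_1,\dots,x_{2r}).
\]
Summing over $a$ gives \eqref{eq:cycle}.

The element $D(\mathbf e_1,\dots,\mathbf e_{2s})$ generates the top degree part of $\Lambda$. Let $\tau:\Lambda\to\Z$ extract its coefficient, and let $\cB\subset\Lambda$ be the unital subring generated by the values of $b$. We next claim that
\begin{equation}\label{eq:divisible}
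\tau\big(D(x_1,\dots,x_{2r})\,g\big)\in p\Z\qquad\text{for } 0\leq r<s \text{ and } g\in\cB,
\end{equation}
where $D=1$ when $r=0$. For $g=1$ the left side is zero by degree. It remains to treat $g=g'\,b(x,y)$ with $g'\in\cB$. The automorphism $\theta_a\mapsto\theta_{a+1}$ of $\Lambda$ fixes all values of $b$ and $D$, and so it preserves $\tau$. Hence the $p$ integers $\tau(D\,g'\,\theta_a(x)\theta_a(y))$ are equal, and their sum is divisible by $p$.

By the case $r=0$ of \eqref{eq:divisible}, we can define an additive map $\phi:\cB\to k$ by
\[
\phi(g)=\tau(g)/p \pmod p.
\]
The set $J=\{g\in\cB\mid\phi(g\cB)=0\}$ is an ideal containing $p$. Put $B=\cB/J$. Then $b$ descends to an alternating map $k^{2s}\times k^{2s}\to B$.

For $1\leq r<s$, equations \eqref{eq:cycle} and \eqref{eq:divisible} give $\tau(f_r\,\cB)\subseteq p^2\Z$, so all values of $f_r$ lie in $J$. For $r>s$, we have $D(x_1,\dots,x_{2r})=0$. On the other hand,
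\[
\phi\big(f_s(\mathbf e_1,\dots,\mathbf e_{2s})\big)=-\big((p-1)!\big)^s\neq 0.
\]
Finally, $f_1(x,y)=-b(x,y)^p$ vanishes in $B$ because $s\geq 2$. The last assertion follows since the Frobenius map is additive.
\end{proof}

\subsection{From forms to groups}

Write $\exp_p(t)=\sum_{j=0}^{p-1}t^j/j!$ for the truncated exponential. In a commutative $k$-algebra, $\exp_p(t+t')=\exp_p(t)\exp_p(t')$ whenever $t$ and $t'$ lie in an ideal whose $p$th power is zero. If $t$ is nilpotent, then $\exp_p(t)-1$ is a unit multiple of $t$.

\begin{lemma}\label{lem:exp}
Let $R$ be a commutative $k$-algebra and let $C=R[\xi_1,\dots,\xi_N]/(\xi_1^p,\dots,\xi_N^p)$. There is a group homomorphism $\Exp:\bigoplus_iR\xi_i\to C^\times$ such that
\[
\Exp(a\xi)=\exp_p(a\xi)
\]
whenever $a\in R$ satisfies $a^p=0$ and $\xi$ is a $k$-linear combination of the $\xi_i$.
\end{lemma}

\begin{proof}
Put $\Exp(\sum_i a_i\xi_i)=\prod_i\exp_p(a_i\xi_i)$. This is a homomorphism because $(\xi_iC)^p=0$. The stated formula holds because $(aC)^p=0$.
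\end{proof}

\begin{lemma}\label{lem:induce}
Let $P\in\fN_c$ be a finite group with a surjection onto a $k$-vector space of dimension at least $c$, and let $Z$ be a central subgroup of $P$ contained in the kernel. Let $C$ be a finite commutative $k$-algebra and $\rho:Z\to C^\times$ a homomorphism. Put
\[
W=C\otimes_{kZ}kP,\qquad H=P\ltimes W.
\]
Let $v_1,\dots,v_l$ be words whose values on $P$ lie in $Z$, and let $t_0,\dots,t_c$ be new variables. Then $[t_0,\dots,t_c,v_1,\dots,v_l]$ is a law of $H$ if and only if
\[
\prod_{j=1}^l\big(\rho(v_j)-1\big)=0
\]
for every substitution of elements of $P$ into the $v_j$.
\end{lemma}

\begin{proof}
The module $W$ is free over $C$, with basis $1\otimes g$ for $g$ in a transversal of $Z$, and each $z\in Z$ acts on it as multiplication by $\rho(z)$. Every value $w$ of $[t_0,\dots,t_c]$ on $H$ lies in $W$. The corresponding value of the whole word is $\prod_j(\rho(v_j)-1)\cdot w$, where the $v_j$ are evaluated in $P=H/W$. This proves one direction.

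For the other, take $t_0=1\otimes 1$, and take $t_1,\dots,t_c\in P$ with linearly independent images. Then $w=1\otimes(t_1-1)\cdots(t_c-1)$. The $2^c$ group elements in this expansion lie in distinct cosets of $Z$, so no nonzero element of $C$ annihilates $w$.
\end{proof}

\subsection{Class three}

We now define the words in Theorem \ref{thm:negative}. Take variables $x_i$ for $i\in\Z/2r$, variables $y_{ij}$ for $i\in\Z/2r$ and $1\leq j\leq 2p-2$, and a separate variable $z_e$ for each of the $pr$ edges $e\in E_r$. Put
\begin{equation}\label{eq:word}
w_r=\Big[t_0,t_1,t_2,t_3,\ \big([x_i,y_{ij}]^p\big)_{i,j},\ \big([x_{e^-},x_{e^+},z_e]\big)_{e\in E_r}\Big],
\end{equation}
where each of the two families is listed in any fixed order. The second family will produce the cycle product $f_r$. The first will remove the unwanted terms forced on us by the Jacobi identity.

\begin{proof}[Proof of Theorem \ref{thm:negative}]
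Fix $s\geq 2$, and take $B$ and $b$ from Proposition \ref{prop:cycles}. Let $N=2s+2s(2p-2)+ps$ be the number of variables $x_i,y_{ij},z_e$ in $w_s$, and let $V=k^N$. We regard $b$ as a form on $V$ by projecting to the first $2s$ coordinates. Define a bilinear map $\beta:V\times V\to B$ on the standard basis by $\beta(\mathbf e_i,\mathbf e_j)=b(\mathbf e_i,\mathbf e_j)$ for $i<j$, and by zero otherwise. Then
\[
b(x,y)=\beta(x,y)-\beta(y,x)\qquad\text{and}\qquad\beta(x,y)^p=0.
\]

\smallskip\noindent\emph{The group $P$.}
Let $\widetilde V=(\Z/p^2)^N$, and let
\[
\cN=\widetilde V\oplus\widetilde V^{\otimes 2}\oplus V^{\otimes 3}
\]
be the quotient of the positive part of the tensor algebra of $\widetilde V$ by the relations $\cN^4=0$ and $p\cN^3=0$. Then $P=1+\cN$ is a finite group of class at most three, and taking the degree one part modulo $p$ is a surjection $P\to V$. For $u\in\cN$ we have
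\[
(1+u)^n=1+nu+\binom n2u^2+\binom n3u^3=1,
\]
since $p^2$ divides $n$ and $\binom n2$, and $p$ divides $\binom n3$. Thus $P\in\fN_3\cap\fB_n$.

The subgroup $Z=1+p\widetilde V^{\otimes 2}+V^{\otimes 3}$ is central, and it is isomorphic to the additive group $V^{\otimes2}\oplus V^{\otimes3}$. For $g,g'\in P$ we have $[g,g']=1+g^{-1}g'^{-1}(gg'-g'g)$. Consequently, if $g,g',g''\in P$ have images $x,x',z\in V$, then
\begin{align*}
[g,g']^p&=1+p\,(xx'-x'x),\\
[g,g',g'']&=1+xx'z-x'xz-zxx'+zx'x,
\end{align*}
where we omit tensor signs. Both elements lie in $Z$.

\smallskip\noindent\emph{The homomorphism $\rho$.}
Put
\[
R=B[\ve_1,\dots,\ve_N]/(\ve_1^p,\dots,\ve_N^p),\qquad C=R[\xi_1,\dots,\xi_N]/(\xi_1^p,\dots,\xi_N^p).
\]
Let $\ve$ and $\xi$ be the linear maps on $V$ with $\ve(\mathbf e_i)=\ve_i$ and $\xi(\mathbf e_i)=\xi_i$. Note that $\ve(x)^p=\xi(x)^p=0$ for all $x\in V$. By multilinearity and Lemma \ref{lem:exp}, there is a homomorphism $\rho:Z\to C^\times$ with
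\[
\rho(1+p\,xy)=\Exp\big(\ve(y)\xi(x)\big),\qquad \rho(1+xx'z)=\Exp\big(\beta(x,x')\xi(z)\big).
\]
Using the same letters for elements of $P$ and their images in $V$, we obtain
\begin{align}
\rho([x,y]^p)&=\exp_p\!\big(\ve(y)\xi(x)\big)\,\exp_p\!\big(-\ve(x)\xi(y)\big),\label{eq:rho2}\\
\rho([x,x',z])&=\exp_p\!\big(b(x,x')\xi(z)\big)\,\exp_p\!\big(-\beta(z,x)\xi(x')\big)\,\exp_p\!\big(\beta(z,x')\xi(x)\big).\label{eq:rho3}
\end{align}
Let $H_s=P\ltimes W$ be the group of Lemma \ref{lem:induce}. It is a finite group in $\fA_p(\fN_3\cap\fB_n)$.

\smallskip\noindent\emph{Evaluating $w_r$.}
Let $r\geq 2$, and substitute arbitrary elements of $P$ for the $x_i$, $y_{ij}$ and $z_e$. Put
\[
S_i=\prod_{j=1}^{2p-2}\big(\rho([x_i,y_{ij}]^p)-1\big),\qquad
\Pi=\prod_iS_i\cdot\prod_{e\in E_r}\big(\rho([x_{e^-},x_{e^+},z_e])-1\big).
\]
By \eqref{eq:rho2}, each factor of $S_i$ lies in the ideal $(\xi(x_i),\ve(x_i))$. The $(2p-1)$st power of this ideal is zero, so
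\[
S_i\,\xi(x_i)=0.
\]
In computing $\Pi$, we may therefore reduce the edge factors modulo all the $\xi(x_i)$. This removes the last two factors of \eqref{eq:rho3}. Hence $\Pi$ is a unit multiple of
\begin{equation}\label{eq:value}
f_r(x_1,\dots,x_{2r})\cdot\prod_iS_i\cdot\prod_{e\in E_r}\xi(z_e).
\end{equation}
If $r\neq s$, this is always zero, and $w_r$ is a law of $H_s$ by Lemma \ref{lem:induce}.

If $r=s$, choose the substitution so that the variables map to distinct standard basis vectors of $V$, with $x_i$ mapping to $\mathbf e_i$. The first factor of \eqref{eq:value} is then a nonzero element of $B$. The part of $S_i$ of lowest degree is
\[
\prod_{j=1}^{2p-2}\big(\ve(y_{ij})\xi(x_i)-\ve(x_i)\xi(y_{ij})\big),
\]
in which the monomial $\xi(x_i)^{p-1}\ve(x_i)^{p-1}\prod_{j<p}\ve(y_{ij})\prod_{j\geq p}\xi(y_{ij})$ has coefficient $\pm1$. So $S_i\neq 0$. The elements $S_i$ and $\xi(z_e)$ have coefficients in $k$ and involve pairwise disjoint sets of variables. Thus \eqref{eq:value} is a tensor product over $k$ of nonzero elements, and $w_s$ is not a law of $H_s$.

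\smallskip
For $I\subseteq\{2,3,\dots\}$, the subvariety of $\fA_p(\fN_3\cap\fB_n)$ defined by the $w_r$ with $r\in I$ contains $H_s$ exactly when $s\notin I$. These subvarieties are therefore distinct. If the one defined by all the $w_r$ had a finite basis, that basis would follow from the laws of $\fA_p(\fN_3\cap\fB_n)$ and finitely many $w_r$. It would then hold in some $H_s$, which is impossible.
\end{proof}

Answering a question of Plotkin and Vovsi, Gupta and Krasil'nikov \cite{GK1} found a relatively free group that satisfies the ascending chain condition on fully invariant subgroups, but whose group algebra in characteristic two fails it for fully invariant ideals. Our construction shows that a free nilpotent group has this property in every positive characteristic.

\begin{corollary}
For every prime $p$, the fully invariant ideals of $\F_p[F/\gamma_4(F)]$ do not satisfy the ascending chain condition.
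\end{corollary}

\begin{proof}
Let $a_r=\prod_v(v-1)$, where $v$ runs over the two families of words in \eqref{eq:word}. Let $W$ be the module used to build $H_s$. The fully invariant ideal $\Id_k(W)$ contains $g-1$ for all $g\in\gamma_4(F)$, and it contains $a_r$ exactly when $r\neq s$.
\end{proof}

\subsection{Prime exponent}

In class five the unwanted terms in \eqref{eq:rho3} can be avoided altogether, and the nilpotent quotient can be taken to have exponent $p$.

\begin{proposition}\label{prop:five}
For every prime $p\geq 7$, the variety $\fA_p(\fN_5\cap\fB_p)$ has continuum many subvarieties.
\end{proposition}

\begin{proof}
Using three separate variables $z_e,z'_e,z''_e$ for each edge, put
\[
v_e=\big[[x_{e^-},x_{e^+}],[z_e,z'_e,z''_e]\big],\qquad w'_r=\big[t_0,\dots,t_5,\ (v_e)_{e\in E_r}\big].
\]
Fix $s\geq 2$, take $B$ and $b$ from Proposition \ref{prop:cycles}, and extend $b$ to $V=k^{2s+3ps}$ as before. Let $\cN=V\oplus\dots\oplus V^{\otimes 5}$ be the truncated tensor algebra, and let $P=1+\cN$. Since $(1+u)^p=1+u^p=1$ for $u\in\cN$, we have $P\in\fN_5\cap\fB_p$.

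Let $L_i\subseteq V^{\otimes i}$ be the degree $i$ part of the free Lie algebra on $V$. The Lie bracket $L_2\otimes L_3\to L_5$ is injective, because the brackets of a basic commutator of weight three with one of weight two are distinct members of a Hall basis \cite{MHall}. Let $Z=1+[L_2,L_3]$, a central subgroup of $P$. Regard $b$ as a linear map on $L_2\cong\bigwedge^2V$. Apply Lemma \ref{lem:exp} with $R=B$ and $N=\dim L_3$, and let $\xi$ be an isomorphism from $L_3$ to the $k$-span of the $\xi_i$. We obtain a homomorphism $\rho:Z\to C^\times$ with
\[
\rho(1+uu'-u'u)=\exp_p\!\big(b(u)\,\xi(u')\big)\qquad\text{for } u\in L_2,\ u'\in L_3.
\]

Substitute elements of $P$ for the variables, and let $u_e\in L_3$ be the left-normed Lie bracket of the images of $z_e,z'_e,z''_e$ in $V$. Then each $v_e$ lies in $Z$, and $\prod_e(\rho(v_e)-1)$ is a unit multiple of
\[
f_r(x_1,\dots,x_{2r})\prod_{e\in E_r}\xi(u_e).
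\]
This vanishes when $r\neq s$. When $r=s$, send the variables to distinct basis vectors, with $x_i\mapsto\mathbf e_i$. The $u_e$ are then linearly independent, so we may choose $\xi$ to send them to distinct variables $\xi_i$, and the product is nonzero. By Lemma \ref{lem:induce}, we obtain a group in $\fA_p(\fN_5\cap\fB_p)$ that satisfies $w'_r$ exactly when $r\neq s$. The conclusion follows as in the proof of Theorem \ref{thm:negative}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:iff}]
Suppose that $\gcd(m,n)=1$. A nilpotent group in $\fA_m(\fN_c\cap\fB_n)$ is the direct product of its Sylow subgroups, each of which lies in $\fA_m$ or in $\fN_c\cap\fB_n$. It therefore has class at most $c$, and Theorem \ref{thm:positive} applies to every subvariety.

Now suppose that $c\geq 5$, that $\gcd(n,30)=1$, and that a prime $p$ divides both $m$ and $n$. Then $p\geq 7$, and $\fA_m(\fN_c\cap\fB_n)$ contains $\fA_p(\fN_5\cap\fB_p)$. By Proposition \ref{prop:five} it has continuum many subvarieties, while only countably many varieties are finitely based.
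\end{proof}

\end{document}
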